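\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,mathtools,geometry,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\HT}{\widetilde{\mathcal H}}
\newcommand{\V}{\mathcal V}
\newcommand{\En}{\mathcal E}
\newcommand{\sH}{\mathsf H}
\newcommand{\st}{\mathsf t}
\newcommand{\sw}{\mathsf w}
\newcommand{\sS}{\mathsf S}
\newcommand{\eps}{\varepsilon}
\newcommand{\tor}{\mathrm{tor}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ran}{ran}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\textbf{Temperley--Lieb--Jones Chains and Minimal Models:\\
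The Koo--Saleur Conjecture and the Stress Tensor}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove the Koo--Saleur conjecture for the periodic critical Temperley--Lieb--Jones chains at $\delta=2\cos(\pi/(k+2))$, for every $k\ge2$. The Fourier modes of the Temperley--Lieb generators converge strongly to the Virasoro operators $L_n+\overline L_{-n}$ of the diagonal minimal model with central charge $1-6/((k+1)(k+2))$, and the limit accounts for all states of low energy. Local unitaries of the chain converge to generators of the Virasoro conformal net. At $k=3$ this identifies the scaling limit of the golden chain with the tricritical Ising model. In the infinite volume ground state, all Schwinger functions of the energy density converge to those of the stress tensor. The main step is a norm bound for inhomogeneous transfer matrices, which follows from unitarity, crossing symmetry and the maximum principle. It gives energy bounds and a wave equation for the energy density, uniformly in the length of the chain. Crossing estimates for the random-cluster model give compactness, and modular invariance identifies the limit.
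\end{abstract}

\tableofcontents

\section{Introduction}

Evans \cite{Ev} constructs a pure ground state $\omega_k$ of the critical Temperley--Lieb--Jones chain and shows that its algebra object is the tensor unit for every $k\ge2$. That calculation does not determine a central charge or a continuum theory. The expected continuum theory is a unitary minimal model \cite{ABF,Hus,Fei}. Koo and Saleur \cite{KS} gave this expectation an algebraic form. They conjectured that the Virasoro algebra is the scaling limit of the Temperley--Lieb algebra, through an explicit Fourier transform of its generators. We prove their conjecture for the unitary chains of type $A$, and we compute the scaling limit of the energy density in $\omega_k$.

\subsection{The chain and the minimal model}

Fix an integer $k\ge2$ and put
\[
 \gamma=\frac\pi{k+2},\qquad \delta=2\cos\gamma,\qquad c_k=1-\frac6{(k+1)(k+2)}.
\]

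\paragraph{The periodic chain.}
For even $N$ let $\HT_N$ be the Hilbert space with orthonormal basis the closed paths of length $N$ on the graph $A_{k+1}$. Let $\HH_N$ be the span of those which start at an odd vertex. The cup--caps $E_j=\delta e_j$, $j\in\Z/N$, act on both spaces in the path representation. They are self-adjoint and satisfy $E_j^2=\delta E_j$ and $E_jE_{j\pm1}E_j=E_j$, and nonadjacent ones commute. At $k=3$, $\HH_N$ is the state space of the golden chain \cite{Fei}. With $e_\infty=\lim_NN^{-1}\|\sum_jE_j\|$ and $a=2\pi/N$, put
\begin{equation}
 h_j=-\frac{\gamma}{\pi\sin\gamma}(E_j-e_\infty),\qquad
 H^N(f)=\frac1a\sum_jf(aj)\,h_j
 \label{eq:density}
\end{equation}
for a smooth function $f$ on $\R/2\pi\Z$. The modes of the energy and momentum densities are
\[
 H^N_n=\frac1a\sum_je^{inaj}h_j,\qquad P^N_n=-\frac ia\sum_je^{inaj}[h_j,h_{j+1}],
\]
and the \emph{Koo--Saleur generators} are
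\[
 L_n^N=\tfrac12(H_n^N+P_n^N)+\tfrac{c_k}{24}\delta_{n0},\qquad
 \overline L{}_{-n}^N=\tfrac12(H_n^N-P_n^N)+\tfrac{c_k}{24}\delta_{n0}.
\]

\paragraph{The minimal model.}
Write $L(c,\Delta)$ for the irreducible Virasoro module of central charge $c$ and lowest weight $\Delta$. The diagonal minimal model is
\[
 \V_k=\bigoplus_\Delta L(c_k,\Delta)\otimes L(c_k,\Delta),
\]
where $\Delta$ runs through the distinct numbers
\[
 \Delta_{r,s}=\frac{((k+2)r-(k+1)s)^2-1}{4(k+1)(k+2)},\qquad1\le r\le k,\quad1\le s\le k+1.
\]
The operators $L_n$ and $\overline L_n$ act on the two factors, and $\overline\V_k$ is the Hilbert space completion. For $f=\sum\hat f_ne^{inx}$ put
\[
 H_n=L_n+\overline L_{-n}-\tfrac{c_k}{12}\delta_{n0},\qquad H(f)=\sum_n\hat f_nH_n .
\]
For real $f$ the operator $H(f)$ is essentially self-adjoint on $\V_k$ \cite{GW}.

\subsection{Results}

\begin{theorem}[Main result]
\label{thm:main}
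For every $k\ge2$ there are partial isometries $J_N:\overline\V_k\to\HH_N$ with the following properties as $N\to\infty$ through the even integers.
\begin{enumerate}[leftmargin=*]
\item If $K$ is not an eigenvalue of $H_0$, then for large $N$ the map $J_N$ takes the spectral subspace $\{H_0\le K\}$ unitarily onto the spectral subspace $\{H_0^N\le K\}$.
\item For smooth $f$ and $\psi\in\V_k$,
\[
 \|H^N(f)J_N\psi-J_NH(f)\psi\|\to0.
\]
\item For $n\in\Z$ and $\psi,\psi'\in\V_k$,
\[
 \langle J_N\psi',L_n^NJ_N\psi\rangle\to\langle\psi',L_n\psi\rangle,\qquad
 \langle J_N\psi',\overline L{}_n^NJ_N\psi\rangle\to\langle\psi',\overline L_n\psi\rangle.
\]
\item For real smooth $f_1,\dots,f_r$ and $\psi\in\overline\V_k$,
\[
 \bigl\|e^{iH^N(f_1)}\cdots e^{iH^N(f_r)}J_N\psi-J_Ne^{iH(f_1)}\cdots e^{iH(f_r)}\psi\bigr\|\to0.
\]
\end{enumerate}
\end{theorem}

Parts (1) and (3) imply that products of Koo--Saleur generators converge when the intermediate states are cut off in energy. This is the form of the conjecture in \cite{KS} and \cite[Section~7]{GJS}. Parts (2) and (4) need no cutoff. If $f$ is supported in an arc, then $e^{iH^N(f)}$ lies in the Temperley--Lieb algebra of that arc, and the limits generate the local algebra of the Virasoro net (Remark~\ref{rem:net}).

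The second result concerns the infinite chain. Let $(\pi,\HH,\Omega)$ be the GNS representation of the state $\omega_k$ of \cite{Ev}. Let $\mathcal L\ge0$, with $\mathcal L\Omega=0$, generate the dynamics of $\sum_{j\in\Z}h_j$. For $f\in C_c^\infty(\R)$ put $h_\ell(f)=\ell\sum_jf(j/\ell)\pi(h_j)$.

\begin{theorem}
\label{thm:line}
For $f_1,\dots,f_r\in C_c^\infty(\R)$ and $s_1,\dots,s_{r-1}>0$, the Schwinger function
\[
 \langle\Omega,h_\ell(f_1)e^{-s_1\ell\mathcal L}h_\ell(f_2)\cdots e^{-s_{r-1}\ell\mathcal L}h_\ell(f_r)\Omega\rangle
\]
converges as $\ell\to\infty$ to the corresponding vacuum Schwinger function of the energy density $T_{00}$ of the Virasoro theory on the line with central charge $c_k$. For $r=2$ the limit is
\[
 \frac{c_k}{4\pi^2}\iint f_1(x)f_2(y)\,\Re\frac1{(s_1+i(x-y))^4}\,dx\,dy .
\]
\end{theorem}

As far as we know, convergence of the Koo--Saleur generators has been proved before only for free fermions. The Ising case $k=2$ is treated in \cite{KS} and by Zini and Wang \cite{ZW}, and Osborne and Stottmeister \cite{OS} obtain strong convergence for lattice fermions, see also \cite{GRS}. For interacting chains the evidence was numerical \cite{KS,MV,GJS}. A related discrete stress tensor for loop models was introduced in \cite{CGS}, where its convergence is proved for the Ising model. The spectrum in (1) was derived from the Coulomb gas by Pasquier \cite{Pas}. Kl\"umper and Pearce \cite{KP} computed the central charge and conformal weights under assumptions on the zeros of transfer matrix eigenvalues. Scaling limits have recently been obtained for the six-vertex height function \cite{DKLM,ADHLM} and for random-cluster interfaces \cite{OAI}. Those results concern macroscopic observables, whereas $H^N(f)$ is a sum of microscopic terms with total size of order $N^2$. We do not use them.

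The two commutator estimates of Proposition~\ref{prop:comm} are the new ingredient. The commutator of $H^N(f)$ with a transfer matrix is a derivative with respect to inhomogeneities, so a norm bound on inhomogeneous transfer matrices bounds it uniformly in $N$. The double commutator with two transfer matrices at distant spectral parameters is small, because the $R$-matrix which exchanges them is almost constant. As in the continuum theory of \cite{BLZ}, the two ends of the range of the spectral parameter record the left and the right moving energy. So in the limit the energy density cannot change both at once, and this splits it into two chiral fields.

Part~\ref{part:lattice} contains the estimates at finite $N$. Section~\ref{sec:transfer} proves the commutator estimates, Section~\ref{sec:eigen} studies the eigenvalues, Section~\ref{sec:energy} derives the energy bounds, and Section~\ref{sec:loops} proves compactness. Part~\ref{part:limit} takes the limit. Section~\ref{sec:vir} obtains the Virasoro relations, Section~\ref{sec:modular} identifies the representation, and Section~\ref{sec:proofs} completes the two theorems. Section~\ref{sec:scope} states what is left open.

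\part{Estimates on the lattice}
\label{part:lattice}

In this part we omit the superscript $N$, and $N$ is large. The positive constants $C$ and $c$ depend only on $k$ unless a subscript says otherwise. Sections~\ref{sec:transfer}--\ref{sec:energy} take place in $\HT_N$.

\section{Transfer matrices and two commutator estimates}
\label{sec:transfer}

\subsection{Faces and rows}

Affine Temperley--Lieb diagrams act between the spaces $\HT_N$, with $\HT_0=\mathbb C^{k+1}$ \cite{Jon}. We read them from bottom to top. A cup or a cap has norm $\sqrt\delta$. An essential circle acts on $\HT_0$ by the adjacency matrix $G$ of $A_{k+1}$. The rotation $S$ by one strand is unitary, satisfies $SE_jS^{-1}=E_{j+1}$, and exchanges $\HH_N$ with its orthogonal complement.

Let $\mathbb S$ be the strip $0\le\Re z\le\pi$, and write $u=\gamma z/\pi$. Let $\kappa$ be the analytic function on $\mathbb S$, positive on $[0,\pi]$, for which $\log|\kappa|$ is the Poisson integral of the boundary values $\log|\sin(\gamma+i\Im u)|$. Then $|\kappa(z)|$ is comparable to $e^{|\Im u|}$, and by symmetry
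\[
 \kappa(\pi-z)=\kappa(z),\qquad\kappa(z)\kappa(z+\pi)=\sin(\gamma-u)\sin(\gamma+u).
\]
The second relation holds first for imaginary $z$. It continues $\kappa$ without zeros to $-\pi/2\le\Re z\le3\pi/2$.

A \emph{face} with parameter $z$ is a crossing of a horizontal curve with a vertical strand, and stands for a sum of two diagrams. The one joining left to top and bottom to right has coefficient $\sin(\gamma-u)/\kappa(z)$. The one joining left to bottom and top to right has coefficient $\sin u/\kappa(z)$. Both coefficients are bounded on $\mathbb S$. If the curve is drawn rising to the right, the face acts on two adjacent strands as
\[
 \check R_j(z)=\frac{\sin(\gamma-u)+\sin u\,E_j}{\kappa(z)}.
\]
If it is drawn falling, the same face acts as $\check R_j(\pi-z)$. This is crossing symmetry. The operators $\check R_j$ satisfy the Yang--Baxter equation \cite{Bax} and $\check R_j(z)\check R_j(-z)=1$, so they are unitary for imaginary $z$. Moreover $\check R_j(z)=\exp(-zh_j+O(z^3))$, where $h_j$ is given by \eqref{eq:density} with a certain real constant for $e_\infty$. We work with this constant. Proposition~\ref{prop:ground} will show that the lowest eigenvalue of $H_0$ is then bounded, so that it is the constant of the introduction.

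The row $t(z_1,\dots,z_N)$ is a closed horizontal curve crossing the strand $j$ in a face with parameter $z_j$. If $z_N=0$, then
\begin{equation}
 t(z_1,\dots,z_N)=\check R_{N-1}(z_{N-1})\cdots\check R_1(z_1)\,S .
 \label{eq:openrow}
\end{equation}
The transfer matrices $t(z)=t(z,\dots,z)$ commute with one another, and $t(z)^*=t(\pi-\bar z)$. A Taylor coefficient of order at most two involves at most two faces. So \eqref{eq:openrow} and its rotations give
\begin{equation}
 t(z)=S\exp\bigl(-azH_0-\tfrac i2az^2P_0+O(z^3)\bigr).
 \label{eq:taylor}
\end{equation}

\subsection{The norm bound}

For a proper arc $J$ of strands, let $t_J(z,z')$ be the row with parameter $z'$ on $J$ and $z$ elsewhere.

\paragraph{The idea of Lemma~\ref{lem:norm}.} On one edge of the strip a face is unitary when its curve rises, and on the other edge it is unitary when its curve falls. On the boundary we therefore pay only for the turning points of the curve, whatever the number of faces.

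\begin{lemma}
\label{lem:norm}
Consider one row $t_J(z_1,z_2)$, or two rows $t_J(z_1,z_2)$ and $t_J(z_3,z_4)$ placed one above the other. In the second case the two horizontal curves may be reconnected by a sideways cup--cap at either or both ends of $J$. If all parameters lie in $\mathbb S$, the resulting operator has norm at most $\delta^4$.
\end{lemma}
\begin{proof}
The operator is a bounded analytic function of the parameters. By the three lines theorem, applied to one variable at a time, we may assume that each has real part $0$ or $\pi$. Draw the corresponding segment rising in the first case and falling in the second, with the upper segment high enough to avoid the lower one. Every face is then a unitary. At the two ends of $J$ the segments can be joined as required by at most four disjoint curves, each creating at most two extrema. The diagram is now a product of unitaries and at most eight cups and caps.
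\end{proof}

By \eqref{eq:openrow}, $t_J(0,z)$ is unitary for imaginary $z$. The three lines theorem gives $\|t_J(0,z)\|\le\delta^{4z/\pi}$ for $0\le z\le\pi$. Differentiating at zero, we obtain
\begin{equation}
 \sum_{j\in J}h_j\ge-C .
 \label{eq:arc}
\end{equation}

\begin{proposition}[Commutator estimates]
\label{prop:comm}
For $z$ in the interior of $\mathbb S$ and $z'\in\mathbb S$,
\begin{align}
 \|[H(f),t(z)]\|&\le\frac{C\|f''\|_1}{\sin\Re z},\label{eq:comm1}\\
 \|[[H(f),t(z)],t(z')]\|&\le\frac{C\|f''\|_1}{\sin\Re z}\,e^{-2\gamma|\Im(z-z')|/\pi}.\label{eq:comm2}
\end{align}
\end{proposition}
\begin{proof}
By the Yang--Baxter equation, $\check R_j(z_{j+1}-z_j)$ intertwines a row with the row in which $z_j$ and $z_{j+1}$ are exchanged. Differentiation at equal parameters gives Sutherland's identity \cite{Sut} in the form $[h_j,t]=\partial_{j+1}t-\partial_jt$, where $\partial_j=\partial/\partial z_j$. Hence
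\[
 [H(f),t(z)]=\sum_jg_j\,\partial_jt,\qquad g_j=\frac{f(aj-a)-f(aj)}a .
\]
The sequence $g$ has mean zero and total variation at most $\|f''\|_1$. It is therefore a combination of indicator functions of proper arcs, with coefficients of total modulus at most $C\|f''\|_1$. The arc $J$ contributes $\partial_\zeta t_J(z,z+\zeta)$ at $\zeta=0$. Lemma~\ref{lem:norm} and Cauchy's estimate on the disc $|\zeta|\le\sin\Re z$ give \eqref{eq:comm1}.

For \eqref{eq:comm2} it suffices in the same way to bound $[t_J(z,z+\zeta),t(z')]$ by $C\theta$ on this disc, where $\theta=e^{-2\gamma|\Im(z-z')|/\pi}$. We may assume that $\theta$ is small. Let $E$ be the sideways cup--cap on the two horizontal curves, and put
\[
 r(z)=1+\frac{\sin u}{\sin(\gamma-u)}E=1-e^{\mp i\gamma}E+O(e^{-2|\Im u|})E\qquad(\Im u\to\pm\infty).
\]
The two limits are invertible, since $1-\delta e^{\mp i\gamma}=-e^{\mp2i\gamma}$. By the Yang--Baxter equation, conjugation by $r_1=r(z+\zeta-z')$ exchanges the two rows over $J$, and conjugation by $r_2=r(z-z')$ exchanges them over its complement. So the product of the rows in one order equals their product in the other order, with $r_1r_2^{-1}$ inserted at one end of $J$ and its inverse at the other. Each insertion is $1+O(\theta)E$. The commutator is thus a combination of three diagrams of Lemma~\ref{lem:norm}, with coefficients $O(\theta)$.
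\end{proof}

\section{Eigenvalues of the transfer matrix}
\label{sec:eigen}

This section expresses the energy of an eigenvector through the zeros of its transfer matrix eigenvalue, and computes the limit of the ground state energy. The scheme of the calculation is that of \cite{Zam,KP}. The information about zeros which it requires is proved in Lemmas~\ref{lem:Y} and~\ref{lem:zerofree}.

\subsection{The fusion relations}

Besides $\HT_N$ we use the standard module $W_N(\alpha)$, $\alpha>0$. Its basis consists of the noncrossing pairings of $N$ points on the boundary of a punctured disc, and an essential circle has weight $\alpha$. On $\HT_N$ and on $W_N(\alpha)$ a row with parameters in $(0,\pi)$ is a nonnegative irreducible matrix, because it contains the terms $S$ and $E_jS$. The matrix $\sum_jE_j$ is nonnegative and irreducible on $\HH_N$ and on $W_N(\alpha)$.

For $0\le\sigma\le\gamma/2$ let $T_1(v)$ be the row with $u_j=\gamma/2+v+(-1)^j\sigma$ and with the denominators $\kappa$ omitted. Put
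\[
 T_0(v)=\bigl(\sin(v+\sigma)\sin(v-\sigma)\bigr)^{N/2},\qquad
 \Phi_p(v)=T_0\bigl(v+\tfrac{p+1}2\gamma\bigr)\,T_0\bigl(v-\tfrac{p+1}2\gamma\bigr).
\]
We use the following algebraic identities. The fused rows $T_p(v)$ are trigonometric polynomials of degree at most $N$. They are polynomials in translates of $T_1$ with scalar meromorphic coefficients, and
\begin{equation}
 T_p(v+\tfrac\gamma2)T_p(v-\tfrac\gamma2)=\Phi_p(v)+T_{p-1}(v)T_{p+1}(v),\qquad p\ge1.
 \label{eq:Tsystem}
\end{equation}
On $\HT_N$ one has $T_{k+1}=0$ \cite{BR,KP}. Fusion is performed face by face, so the staggering $\sigma$ only enters through $T_0$. On $W_N(2)$, for $\sigma=0$, one has $T_{k+2}(v)=T_k(v)\pm2T_0(v+\pi/2)$ \cite{MPR}, \cite[Section~4]{MKP}. The sign will not matter. For the six-vertex form of these identities, with staggering, see \cite[Sections~3 and~4]{KSS}.

We consider two cases. In case~(A) we take any joint eigenvector of the rows in $\HT_N$. In case~(D) we take the Perron--Frobenius vector in $W_N(2)$. The letters $T_p$ now denote eigenvalues. A reflection of the ring carries $T_1(v)$ to $T_1(-v)$, so the Perron--Frobenius eigenvalue is even in $v$ and real for imaginary $v$. For $\sigma=0$ this reality holds for every eigenvalue in case~(A), by self-adjointness.

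Put $Y_p=T_{p-1}T_{p+1}/\Phi_p$. Take $\sigma=0$ and regard $Y_p$ as a function of $w=e^{i\pi v/\gamma}$ in the right half-plane. In case~(A) attach $Y_1,\dots,Y_{k-1}$ to the vertices of the graph $\mathsf D=A_{k-1}$. In case~(D) we have $1+Y_{k+1}=(1+Y_*)^2$ with $Y_*=\pm T_k(v)/T_0(v+\pi/2)$. We then attach $Y_1,\dots,Y_k$ to the chain of $\mathsf D=D_{k+2}$ and $Y_*$ to both vertices of its fork. All these functions are bounded and analytic in the right half-plane, and \eqref{eq:Tsystem} gives, for every vertex $p$ of $\mathsf D$,
\begin{equation}
 Y_p(ix)Y_p(-ix)=\prod_{p'\sim p}\bigl(1+Y_{p'}(x)\bigr),\qquad x>0 .
 \label{eq:Ysystem}
\end{equation}

Write $\st(w)=t(z)$ for $w=e^{iz}$ in the upper half-plane, and let $\Lambda(w)$ be its eigenvalue. Then
\begin{equation}
 \Lambda(-\bar w)=\overline{\Lambda(w)},\qquad\Lambda(w)\Lambda(e^{i\pi}w)=1+Y_1(w)\quad(|\arg w|\le\pi/2),
 \label{eq:inversion}
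\end{equation}
where the second identity uses the continuation of $\kappa$.

\begin{lemma}
\label{lem:Y}
Let $s(\xi)=1/(2\pi\cosh\xi)$. In both cases
\begin{equation}
 \log|Y_p(e^\xi)|\le\delta_{p1}N\log|\tanh(\xi/2)|+\sum_{p'\sim p}\int s(\xi-\xi')\log|1+Y_{p'}(e^{\xi'})|\,d\xi' .
 \label{eq:subsol}
\end{equation}
Moreover $|Y_p(x)|\le C$ for $x>0$, and
\begin{equation}
 |Y_1(w)|\le C\Bigl|\frac{w-1}{w+1}\Bigr|^N\qquad(\Re w\ge0).
 \label{eq:Y1}
\end{equation}
\end{lemma}
\begin{proof}
The factor $T_0$ gives $Y_1$ a zero of order $N$ at $w=1$. Divide it out by the Blaschke factor in \eqref{eq:Y1}. Poisson's inequality in the right half-plane and \eqref{eq:Ysystem} give \eqref{eq:subsol}. Since $\int s=\frac12$, the finite numbers $m_p=\sup_{x>0}\log(1+|Y_p(x)|)$ satisfy $m_p\le\log2+\frac12\sum_{p'\sim p}m_{p'}$. The graph $\mathsf D$ has norm less than $2$, so $m_p\le C$. The function $Y_1$ is real on the positive axis, so $|Y_1(ix)|=|Y_1(-ix)|\le C$ by \eqref{eq:Ysystem}. The maximum principle gives \eqref{eq:Y1}.
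\end{proof}

\subsection{Zeros and energy}

For $|\arg w|\le\pi/4$ the bound \eqref{eq:Y1} is at most $C\exp(-cN\min(|w|,|w|^{-1}))$. By \eqref{eq:inversion}, the zeros $w_i$ of $\Lambda$ in the upper half-plane therefore satisfy
\begin{equation}
 C/N\le|w_i|\le N/C\quad\Longrightarrow\quad\pi/4\le\arg w_i\le3\pi/4 .
 \label{eq:sector}
\end{equation}
Since $\Lambda$ is a nonzero trigonometric polynomial in $u$ divided by $\kappa^N$, the Poisson--Jensen formula applies,
\begin{equation}
 \log|\Lambda(w)|=\sum_i\log\Bigl|\frac{w-w_i}{w-\bar w_i}\Bigr|+\frac1{2\pi}\int_\R\frac{\Im w}{|w-x|^2}\log\bigl(1+Y_1(|x|)\bigr)dx .
 \label{eq:jensen}
\end{equation}
By \eqref{eq:taylor} its normal derivative at $w=1$ gives the eigenvalue $\En$ of $H_0$,
\begin{equation}
 a\En=\sum_i\frac{2\Im w_i}{|1-w_i|^2}-\frac1{2\pi}\int_\R\frac{\log(1+Y_1(|x|))}{(x-1)^2}\,dx .
 \label{eq:energy}
\end{equation}
By \eqref{eq:Y1} the positive part of the logarithm contributes $O(1/N)$. So the positive measure
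\[
 \nu=\sum_i2\Im w_i\,\delta_{w_i}+\frac1{2\pi}\bigl|\log(1+Y_1(|x|))\bigr|\,dx
\]
satisfies
\begin{equation}
 \int|1-\zeta|^{-2}d\nu(\zeta)=a\En+O(1/N).
 \label{eq:nu}
\end{equation}
The disc $|\zeta-1|<\frac12$ contributes $O(1/N)$ to this integral, by \eqref{eq:Y1} and \eqref{eq:sector}. We also have
\begin{equation}
 \frac{2\Im w\Im\zeta}{|w-\bar\zeta|^2}\le-\log\Bigl|\frac{w-\zeta}{w-\bar\zeta}\Bigr|\le\frac{2\Im w\Im\zeta}{|w-\zeta|^2}.
 \label{eq:green}
\end{equation}
The first inequality, with \eqref{eq:jensen} and \eqref{eq:nu}, shows that every eigenvalue obeys
\begin{equation}
 |\Lambda(ir)|\le\exp\bigl((C_r-c_r\En)/N\bigr),\qquad r>0 .
 \label{eq:domination}
\end{equation}

\subsection{The ground state energy}

\begin{lemma}
\label{lem:zerofree}
For the Perron--Frobenius vector in $\HT_N$, the functions $Y_p$ are nonnegative on the positive axis, and \eqref{eq:subsol} is an equality.
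\end{lemma}
\begin{proof}
We show that $T_1,\dots,T_k$ have no zeros in $|\Re v|\le\gamma/2$, by continuity in $\sigma$. At $\sigma=\gamma/2$ the row $T_1(0)$ is a multiple of a row of caps on the odd bonds followed by a row of cups on the even bonds. Its nonzero spectrum is that of a multiple of $G$, so its largest eigenvalue is still simple. Hence the Perron--Frobenius vector is continuous on $0\le\sigma\le\gamma/2$. At $\sigma=\gamma/2$ it is the row of cups applied to the Perron--Frobenius vector of $G$. On three strands, with $\cup_j$ the cup on the strands $j,j+1$,
\[
 \bigl(\sin(\gamma-v)+\sin v\,E_2\bigr)\bigl(-\sin v+\sin(\gamma+v)E_1\bigr)\cup_2=\sin(\gamma-v)\sin(\gamma+v)\cup_1 .
\]
So the horizontal curve slides off every cup and leaves an essential circle. With \eqref{eq:Tsystem} this gives
\[
 T_p(v)=(-1)^{pN/2}\frac{\sin(p+1)\gamma}{\sin\gamma}\Bigl(\sin\bigl(v+\tfrac{p+1}2\gamma\bigr)\sin\bigl(v-\tfrac{p+1}2\gamma\bigr)\Bigr)^{N/2},
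\]
and the claim holds at $\sigma=\gamma/2$.

The coefficients of $e^{\pm iNv}$ in the row $T_1(v)$ are matrices independent of $\sigma$. By continuity and \eqref{eq:Tsystem}, the extreme coefficients of the eigenvalues $T_1,\dots,T_k$ are nonzero constants. No zeros can come from infinity, so the set of $\sigma$ for which the claim holds is open. The $T_p$ are real for imaginary $v$, by \eqref{eq:Tsystem}. For $\sigma$ in our set $Y_p$ cannot change sign there, so $Y_p\ge0$ by its value at infinity. Thus
\[
 |T_p(v\pm\gamma/2)|^2\ge\Phi_p(v)>0\qquad(v\in i\R,\ 1\le p\le k).
\]
This inequality passes to limits in $\sigma$ and excludes zeros on the boundary of the strip. By Hurwitz's theorem the set is closed. It therefore contains $\sigma=0$, where Poisson's formula applies with equality.
\end{proof}

Let $\En_N$ be the lowest eigenvalue of $H_0$ on $\HH_N$, equivalently on $\HT_N$. Let $\En_N(\alpha)$ be its eigenvalue on the Perron--Frobenius vector of $W_N(\alpha)$.

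\begin{proposition}
\label{prop:ground}
We have $\En_N\to-c_k/12$ and $\liminf\En_N(2)\ge-1/12$.
\end{proposition}
\begin{proof}
Consider the system on $\mathsf D$
\begin{equation}
 \log y_p(\xi)=-\delta_{p1}e^{-\xi}+\sum_{p'\sim p}(s*l_{p'})(\xi),\qquad l_p=\log(1+y_p).
 \label{eq:TBA}
\end{equation}
It defines a monotone map on bounded nonnegative families $(l_p)$. This map is a contraction for the supremum norm weighted by the Perron--Frobenius vector of $\mathsf D$, compare \cite{HR}. So there is a unique bounded solution, and it lies between any bounded subsolution and supersolution. It is smooth, and it is nondecreasing because the map preserves that property. Its limit at $+\infty$ is the positive solution of $y_p^2=\prod_{p'\sim p}(1+y_{p'})$ on $\mathsf D$. At $-\infty$ we have $y_1=0$, and the other limits solve the same equations on $\mathsf D\setminus\{1\}$.

Let $\mathsf L$ be the Rogers dilogarithm. On an $ADE$ graph with $n$ vertices and Coxeter number $h$, the positive constant solution satisfies \cite{Nak}
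\[
 \frac6{\pi^2}\sum_p\mathsf L\Bigl(\frac{y_p}{1+y_p}\Bigr)=\frac{nh}{h+2}.
\]
The difference $c_{\mathsf D}$ between these values for $\mathsf D$ and $\mathsf D\setminus\{1\}$ is $c_k$ in case~(A) and $1$ in case~(D). By the definition of $\mathsf L$,
\[
 \sum_p\int\bigl(l_p(\log y_p)'-l_p'\log y_p\bigr)d\xi=\frac{\pi^2c_{\mathsf D}}3 .
\]
Substitute \eqref{eq:TBA}. The convolution terms cancel, since $s$ is even, $l_p$ is bounded and $l_p'$ is integrable. After an integration by parts there remains $\int e^{-\xi}l_1\,d\xi=\pi^2c_{\mathsf D}/6$.

By \eqref{eq:subsol} and Fatou's lemma, $\limsup_N|Y_p((2Ne^\xi)^{\pm1})|$ is a bounded subsolution of \eqref{eq:TBA}. For the ground state, Lemma~\ref{lem:zerofree} shows that the lower limit is a supersolution, so these functions converge to $y_p(\xi)$. In \eqref{eq:energy} substitute $|x|=(2Ne^\xi)^{\pm1}$ on the four regions determined by the signs of $x$ and $\log|x|$. The bound \eqref{eq:Y1} provides domination. For the ground state there are no zeros $w_i$, and $\En_N\to-(2\pi^2)^{-1}\int e^{-\xi}l_1\,d\xi=-c_k/12$. In case~(D) the zeros contribute nonnegatively, which gives the inequality.
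\end{proof}

The next lemma will single out the diagonal modular invariant.

\begin{lemma}
\label{lem:light}
For $k\ge4$ there is an $S^2$-invariant eigenvector in $\HH_N$ whose energy $\En_N'$ satisfies $\En'_N>\En_N$ and $\limsup(\En_N'-\En_N)<2\Delta_{3,3}$.
\end{lemma}
\begin{proof}
Let $\alpha>0$ be an eigenvalue of $G$. Applying pairings to its eigenvector in $\HT_0$ gives a module map $W_N(\alpha)\to\HT_N$. The images of any two pairings have positive inner product. So the Perron--Frobenius vector has a nonzero $S$-invariant image, whose component in $\HH_N$ is an $S^2$-invariant eigenvector of energy $\En_N(\alpha)$. For $\alpha=\delta$ it is nonnegative, so $\En_N(\delta)=\En_N$. Put $\En_N'=\En_N(2\cos2\gamma)$.

The function $\En_N(\alpha)$ is strictly decreasing. It is concave in $\log\alpha$, because the spectral radius of a matrix with log-convex entries is log-convex \cite{Kin}. Hence
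\[
 \En'_N-\En_N\le\vartheta\,\bigl(\En_N-\En_N(2)\bigr),\qquad\vartheta=\frac{\log(\cos\gamma/\cos2\gamma)}{-\log\cos\gamma}.
\]
Since $\sin^2\gamma\le\frac14$, we have $\cos^9\gamma\le(1-\sin^2\gamma)^3<\cos2\gamma$, that is $\vartheta<8$. Now use Proposition~\ref{prop:ground} and $8(1-c_k)/12=2\Delta_{3,3}$.
\end{proof}

\section{Energy bounds}
\label{sec:energy}

We now recover the energy and momentum from the transfer matrices by a contour integral, and apply Proposition~\ref{prop:comm} under the integral. Let $\Pi_K$ be the spectral projection of $H_0$ for $(-\infty,K]$, where always $K\ge1$. Define the momentum $P$, with integer spectrum in $(-N/4,N/4]$, by $S^2=e^{2iaP}$. Put
\[
 Q_\pm=\tfrac12(H_0\pm P),\qquad\sH=H_0-\En_N,\qquad\eta=4\gamma/\pi\le1,
\]
and let $A_R$ be the half-annulus $R^{-1}\le|w|\le R$, $\Im w\ge0$.

\subsection{The left and right moving energies}

\begin{lemma}
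\label{lem:log}
There is $C_1\ge1$ such that, if $R=N/(C_1K)\ge2$, then $\|(\st(w)^2-1)\Pi_K\|\le\frac12$ for $w\in A_R$.
\end{lemma}
\begin{proof}
Take an eigenvalue with $\En\le K$. By \eqref{eq:nu}, $\int(1+|\zeta|^2)^{-1}d\nu\le CK/N$. A zero in the sector of \eqref{eq:sector} contributes at least $c\min(|w_i|,|w_i|^{-1})$ to this integral. So for large $C_1$ there are no zeros in $A_{4R}$.

Let $w\in A_{2R}$. For $\zeta\notin A_{4R}$ we have $\Im w/|w-\zeta|^2\le CR/(1+|\zeta|^2)$. By \eqref{eq:green} these points contribute at most $CRK/N=C/C_1$ in modulus to \eqref{eq:jensen}. By \eqref{eq:Y1} the real points of $A_{4R}$ contribute at most $Ce^{-cC_1}$. Thus $\bigl|\log|\Lambda(w)|\bigr|\le C/C_1$. By \eqref{eq:inversion} and \eqref{eq:Y1} this bound extends to $-\pi/4\le\arg w\le5\pi/4$. Since $\Lambda$ is real on the imaginary axis, the interior estimate for the conjugate harmonic function gives $|\log\Lambda^2|\le C/C_1$ on $A_R$.
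\end{proof}

We call $K$ \emph{low} if $N/(C_1K)\ge2$. On $\ran\Pi_K$ we then define $F(w)=\frac12\log\st(w)^2$ by the power series. By \eqref{eq:taylor},
\begin{equation}
 F(1)=iaP,\qquad F'(1)=iaH_0,\qquad(w\partial_w)^2F(1)=iaP_0 .
 \label{eq:F1}
\end{equation}

\begin{proposition}
\label{prop:chiral}
Let $K$ be low and $X=\Pi_KH(f)\Pi_K$. Then
\begin{align}
 \|[X,Q_\pm]\|&\le CK\|f''\|_1+Ce^{-K}\|X\|,\label{eq:Q1}\\
 \|[[X,Q_+],Q_-]\|&\le CK^2(K/N)^\eta\|f''\|_1+CKe^{-K}\|X\|.\label{eq:Q2}
\end{align}
For fixed $K$ and $r>0$ we have, on $\ran\Pi_K$ as $N\to\infty$,
\begin{equation}
 F(ir)=-a(rQ_++r^{-1}Q_-)+O(N^{-2}),\qquad P_0=P+O(N^{-1}).
 \label{eq:Fasym}
\end{equation}
\end{proposition}
\begin{proof}
Put $m(\zeta)=(1-R^{-2}\zeta^2)(1-R^{-2}\zeta^{-2})$. By \eqref{eq:inversion} the operator $F(x)+F(-x)$ has eigenvalues $\log(1+Y_1(x))$, so its norm is at most $C|(x-1)/(x+1)|^N$ for $R^{-1}\le x\le R$. Cauchy's formula on $A_R$ reads
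\begin{equation}
 m(w)F(w)=\frac1{2\pi i}\int_{\text{arcs}}\frac{2w\,m(\zeta)F(\zeta)}{\zeta^2-w^2}\,d\zeta+\frac1{2\pi i}\int_{1/R}^R\frac{2w\,m(x)\bigl(F(x)+F(-x)\bigr)}{x^2-w^2}\,dx .
 \label{eq:cauchy}
\end{equation}
The last numerator vanishes to order $N$ at $x=1$, so we may differentiate twice at $w=1$.

We have $m(1)\ge\frac9{16}$ and $m'(1)=0$. The kernels for $F'(1)+F(1)$ and $F'(1)-F(1)$ are $4\zeta^2/(\zeta^2-1)^2$ and $4/(\zeta^2-1)^2$. On the arcs $|m(\zeta)|\le C\sin\varphi$, where $\varphi=\arg\zeta$. Hence $Q_+\Pi_K$ is the integral of $F$ against a measure bounded by $CK\sin\varphi\,d\varphi$ on the outer arc and by $CKR^{-2}\sin\varphi\,d\varphi$ on the inner arc, plus a remainder of norm at most
\[
 CN\int_{1/R}^R\frac{1+x^2}{(x^2-1)^2}\Bigl|\frac{x-1}{x+1}\Bigr|^Ndx\le Ce^{-N/R}\le Ce^{-K}.
\]
The same holds for $Q_-$ with the arcs exchanged. In particular $\|Q_\pm\Pi_K\|\le CK$.

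The power series gives $\|[Z,F(\zeta)]\|\le C\|[Z,\st(\zeta)]\|$ for every operator $Z$ on $\ran\Pi_K$. Since the transfer matrices commute, this can be applied twice in a double commutator. Now \eqref{eq:comm1} gives \eqref{eq:Q1}, the factor $\sin\varphi$ cancelling the denominator. In \eqref{eq:Q2}, two points on different arcs gain $R^{-\eta}$ from \eqref{eq:comm2}, and two points on the same arc gain $R^{-2}$ from the measures. The remainders give the last term.

Finally fix $K$. In \eqref{eq:cauchy} the range $N^{-1/2}\le x\le N^{1/2}$ contributes $O(e^{-\sqrt N})$. For $|\zeta|\ge N^{1/2}$ the kernel is $2w\zeta^{-2}(1+O(N^{-1}))$, and for $|\zeta|\le N^{-1/2}$ it is $-2w^{-1}(1+O(N^{-1}))$. The integral of the norm over each of these two ranges is $O(N^{-1})$. Hence $F(w)=wA+w^{-1}B+O(N^{-2})$ for operators $A,B$ independent of $w$. This holds at $w=ir$, and with two derivatives at $w=1$. Comparison with \eqref{eq:F1} gives \eqref{eq:Fasym}.
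\end{proof}

For low $K$, Lemma~\ref{lem:log} gives $|P|\le N/20$ on $\ran\Pi_K$. Since $S^2H_nS^{-2}=e^{-2ina}H_n$, it follows that
\begin{equation}
 [P,\Pi_KH_n\Pi_K]=-n\,\Pi_KH_n\Pi_K\qquad(|n|\le N/4).
 \label{eq:momentum}
\end{equation}
Thus \eqref{eq:Q2} is an approximate form of the wave equation $[H_0,[H_0,H_n]]=n^2H_n$.

\subsection{Bounds at all energies}

At energies of order $N$ and above we use conservation of the energy current. The Temperley--Lieb relations give
\[
 \Bigl[\sum_iE_i,[E_j,E_{j+1}]\Bigr]=\tau_j-\tau_{j+1},\qquad\tau_j=[E_{j-1},[E_j,E_{j+1}]]-2E_j .
\]
Two summations by parts yield
\begin{equation}
 [H_0,[H_0,H(f)]]=\text{const}\cdot N^3\sum_j\bigl(f(aj+a)-2f(aj)+f(aj-a)\bigr)\tau_j ,
 \label{eq:current}
\end{equation}
which has norm at most $CN^2\|f''\|_1$. We also use an elementary fact about self-adjoint matrices $A,B$ for which the spectrum of $A$ lies at least $d$ above that of $B$. Since $Z=\int_0^\infty e^{-sA}(AZ-ZB)e^{sB}ds$,
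\begin{equation}
 \|Z\|\le d^{-1}\|AZ-ZB\|.
 \label{eq:sylvester}
\end{equation}

\begin{proposition}[Energy bounds]
\label{prop:bounds}
\leavevmode
\begin{enumerate}[leftmargin=*]
\item If $0<\eps\le1$ and $f$ is real with $\|f\|_\infty+\|f'\|_1+\eps\|f''\|_1\le1$, then $\pm H(f)\le C(\sH+\eps^{-1})$.
\item $\|H_n\Pi_K\|\le C(1+n^2)K$ for all $n$ and $K$.
\item If $\psi_N$ are unit eigenvectors of $H_0$ with bounded energies, then for every $n$
\[
 \lim_{K\to\infty}\limsup_{N\to\infty}\|(1-\Pi_K)H_n\psi_N\|=0 .
\]
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1, compressions.} Put $X_f=\Pi_KH(f)\Pi_K$. We show that
\begin{equation}
 \|X_f\|\le CK(\|f\|_\infty+\|f'\|_1)+C\|f''\|_1 .
 \label{eq:diag}
\end{equation}
We may assume that $f$ has mean zero. Applying \eqref{eq:arc} to an arc $J$ and to its complement gives $-CN\le a^{-1}\sum_{j\in J}h_j\le H_0+CN$. Writing $f$ as a combination of indicator functions of arcs proves \eqref{eq:diag} when $K$ is not low.

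For low $K$ let $g$ be the primitive of $f$ with mean zero. Taylor's formula gives
\[
 \|S^{-1}H(g)S-SH(g)S^{-1}-2aH(f)\|\le Ca\|f''\|_1 .
\]
Since $\|[S^2,X_g]\|\le2a\|[P,X_g]\|$, the estimate \eqref{eq:Q1} shows that
\[
 \|X_f\|\le C(K\|f'\|_1+\|f''\|_1)+Ce^{-K}\|X_g\|.
\]
Let $M<\infty$ be the supremum of $\|X_f\|/(K\|f'\|_1+\|f''\|_1)$ over $f\ne0$ with mean zero. The denominator for $g$ is at most a constant times that for $f$, so $M\le C+Ce^{-K}M$. This bounds $M$ once $K$ exceeds a constant. Smaller $K$ are covered by monotonicity.

\emph{Step 2, transitions between energy scales.} Put $Z_K(f)=(\Pi_{2K}-\Pi_K)H(f)\Pi_{K/2}$ for $K\ge2$. Then
\begin{align}
 \|Z_K(f)\|&\le C\|f''\|_1,\label{eq:off1}\\
 \|Z_K(e^{inx})\|&\le Cn^2\bigl(\min(K/N,N/K)^\eta+e^{-K}\bigr)\qquad(K\ge4|n|).\label{eq:off2}
\end{align}
If $2K$ is not low, both follow from \eqref{eq:current} and two applications of \eqref{eq:sylvester}. Let $2K$ be low and subtract the mean of $f$. Then \eqref{eq:Q1} and \eqref{eq:diag} bound the compression of $[H_0,H(f)]$ to $\ran\Pi_{2K}$ by $CK\|f''\|_1$, and \eqref{eq:sylvester} gives \eqref{eq:off1}. For $X=\Pi_{2K}H_n\Pi_{2K}$, \eqref{eq:momentum} gives
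\[
 4[[X,Q_+],Q_-]=(\operatorname{ad}H_0-n)(\operatorname{ad}H_0+n)X .
\]
Now \eqref{eq:Q2}, \eqref{eq:diag} and two applications of \eqref{eq:sylvester} with $d=K/4$ give \eqref{eq:off2}.

\emph{Step 3, the three assertions.} For (1), decompose the spectrum of $H_0$ at the points $K_m=2^m/\eps$, $m\ge0$. The block $(m,m')$ of $H(f)$ has norm at most $C\sqrt{K_mK_{m'}}$ if $|m-m'|\le1$, by \eqref{eq:diag}. Otherwise its norm is at most $C/\eps=C2^{-(m+m')/2}\sqrt{K_mK_{m'}}$, by \eqref{eq:off1}. Schur's test gives (1). For (2), use \eqref{eq:diag} up to the energy $2K+4|n|$, and sum \eqref{eq:off2} over the dyadic shells above it.

For (3), fix a small $\theta>0$. By \eqref{eq:off2} the energies between $K$ and $\theta N$ contribute at most $C_n(\theta^\eta+e^{-K})$. For higher energies take $f=\cos nx$ or $\sin nx$, and put $A=N^{-2}[H_0,[H_0,H(f)]]$. By \eqref{eq:current}, $A$ is a self-adjoint sum of $N$ local terms of norm $O(1/N)$, so $\|A\|$ and $\|[A,[H_0,A]]\|$ are bounded. If $\En$ is the energy of $\psi_N$, then
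\[
 2\langle A\psi_N,(H_0-\En)A\psi_N\rangle=\langle\psi_N,[A,[H_0,A]]\psi_N\rangle .
\]
So $\|\sH^{1/2}A\psi_N\|$ is bounded, and
\[
 \|(1-\Pi_{\theta N})H(f)\psi_N\|\le C\theta^{-2}\|(1-\Pi_{\theta N})A\psi_N\|=O(\theta^{-5/2}N^{-1/2}).
\]
Let $N\to\infty$, then $K\to\infty$ and $\theta\to0$.
\end{proof}

\section{Loop representation on the torus}
\label{sec:loops}

This section shows that only boundedly many states lie below a given energy, and that a small local perturbation cannot tell them apart. From now on all operators and traces are on $\HH_N$.

We use the quantum random-cluster model with $q=\delta^2$, in the notation of \cite[Section~8]{Ev}. Events on odd bonds are cuts, of weight $q^{-1}$, events on even bonds are bridges, of weight $1$, and each cluster has weight $q$. Write $\phi^\zeta_B$ for the measure in a region $B$ with boundary condition $\zeta$, where $0$ is free and $1$ is wired, and $\phi$ for the infinite volume measure. We use the FKG inequality, comparison of boundary conditions and the domain Markov property. The one deeper input is the crossing theorem of \cite{DCLM}, see \cite[Lemmas~8.1 and~8.2]{Ev}. A large rectangle of given aspect ratio has a primal crossing, and likewise a dual crossing, with probability bounded below, uniformly in its size and in the configuration outside a proportionally enlarged rectangle. Consequently, as the ratio of its radii tends to infinity, an annulus contains a primal circuit, a dual circuit and a loop around its hole with conditional probability tending to one.

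Expand $\Tr e^{T\sum e_j}$ in time-ordered products. A diagram on the torus with $m>0$ noncontractible loops has trace $\frac12\Tr G^m$ times a factor $\delta$ for each contractible loop. For $m=0$ the first factor is the number of vertices of $A_{k+1}$ of one parity \cite{Pas}. By Euler's formula the total number of loops is
\[
 2\,\#\text{clusters}-\#\text{cuts}+\#\text{bridges}-2g,
\]
where $g=1$ if a primal cluster wraps the torus in two directions and $g=0$ otherwise. Hence
\begin{equation}
 \Tr e^{T\sum_je_j}=Z^\tor(T)\,\phi^\tor[\sw],
 \label{eq:torus}
\end{equation}
where $Z^\tor$ and $\phi^\tor$ are the random-cluster partition function and measure on the torus. The topological weight $\sw$ lies between two positive constants. For $m>0$ it is $\frac12\Tr(G/\delta)^m$, and since $m$ is even this tends to $1$ as $m\to\infty$. The operator $e^{-\beta H_0}$ corresponds, up to a scalar, to $T$ equal to a fixed multiple of $\beta N$.

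\begin{lemma}[Compactness]
\label{lem:compact}
For every $\beta>0$, $\sup_N\Tr e^{-\beta\sH}<\infty$. There is $g_0>0$ such that, for large $N$, all eigenvalues of $\sH$ other than the simple eigenvalue $0$ are at least $g_0$.
\end{lemma}
\begin{proof}
Consider the cylinder with times in $[-T/2,T/2]$ and boundary condition $\zeta$. Let $n^\zeta$ be the number of additional clusters created by cutting every primal line at time zero, and put $\rho_\zeta=\phi^\zeta[q^{n^\zeta}]$. The function $n^\zeta$ is decreasing both in the configuration and in $\zeta$, so $\rho_1\le\rho_\zeta\le\rho_0$. Let $p$ be the wired probability that each half of the cylinder contains a dual circuit winding around it. Given the outermost such circuits, the region between them carries the free measure, so the conditional expectation of $q^{n^1}$ is at least $\rho_0$. Thus $p\rho_0\le\rho_\zeta\le\rho_0$ for every $\zeta$.

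Let $Z^0(T)$ be the partition function of the free cylinder of length $T$. By the Markov property, the ratios
\[
 \frac{Z^0(jT)}{Z^\tor(jT)}\qquad\text{and}\qquad\frac{Z^0(jT)Z^0(T)}{Z^0((j+1)T)}
\]
are averages of the $\rho_\zeta$ for every $j\ge1$. Hence
\[
 Z^\tor(jT)\ge Z^0(jT)/\rho_0\ge\bigl(Z^0(T)/\rho_0\bigr)^j\ge\bigl(pZ^\tor(T)\bigr)^j .
\]
Take $j$th roots and let $j\to\infty$. With \eqref{eq:torus} this gives $\Tr e^{-\beta\sH}\le p^{-1}\phi^\tor[\sw]$.

For fixed $\beta$ the crossing theorem and the FKG inequality bound $p$ from below. As $\beta\to\infty$, the numbers of alternating primal and dual circuits in disjoint slabs tend to infinity in probability, uniformly in large $N$. So $p\to1$ and $\phi^\tor[\sw]\to1$. For some $\beta$ the trace is therefore at most $\frac32$, which gives the gap.
\end{proof}

\begin{lemma}[Local perturbations]
\label{lem:local}
There is a nondecreasing function $\theta$, with $\theta(\eps)\to0$ as $\eps\to0$, which has the following property. Let $\eps$ be small and $\eps N\ge1$. Let
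\[
 V=\prod_ie^{-s_i(\sH+H(f_i))},\qquad s=\sum_is_i\le\eps,
\]
where $s_i\ge0$ and the real functions $f_i>-1$ are supported in $[-\eps,\eps]$. There is a number $v>0$, which depends on the couplings $f_i(aj)$ and the times $s_i/a$ but not otherwise on $N$, such that in Hilbert--Schmidt norm
\[
 \|e^{-\sH}(V-ve^{-s\sH})e^{-\sH}\|_2\le\theta(\eps)\,v .
\]
\end{lemma}
\begin{proof}
Let $B\subset B'\subset B''$ be concentric boxes with sizes of order $\eps N$, $\eps^{1/2}N$ and $\eps^{1/4}N$. Under any boundary condition on $B'$, primal and dual circuits surround $B$ with probability at least $p$, where $p\to1$ as $\eps\to0$. Conditioning on the outermost circuit gives $\phi^0_{B'}(A)\ge p\,\phi^1_{B'}(A)$ for increasing events $A$ depending on $B$, and $\phi^1_{B'}(A)\ge p\,\phi^0_{B'}(A)$ for decreasing ones.

The density of $\phi^\zeta_{B'}$ with respect to $\phi^0_{B'}$ is an increasing function. By comparison of boundary conditions, so is its conditional expectation $D$ given the configuration in $B$. The two inequalities, applied to $\{D>1/p\}$ and $\{D<p\}$, show that $p\le D\le1/p$ almost surely. So for every $\zeta$ the law in $B$ has density $1+o(1)$ with respect to $\phi$.

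Now take one such box, or two at distance of order $N$, in a torus of length at least of order $N$. Let $\sw'$ be the weight computed after deleting the cuts and bridges in the boxes $B'$. It equals $\sw$ if each $B'$ is surrounded by a loop in $B''$, and this has probability $1-o(1)$ given the configuration in the boxes $B'$. For nonnegative functions $\mathsf F_j$ of the configurations in the boxes $B$, the Markov property therefore gives
\begin{equation}
 \phi^\tor\Bigl[\sw\prod_j\mathsf F_j\Bigr]=(1+o(1))\,\phi^\tor[\sw]\prod_j\phi[\mathsf F_j],
 \label{eq:ratio}
\end{equation}
uniformly in the functions and in the length of the torus.

Replacing $e^{-s\sH}$ by $V$ inside a trace multiplies the weight of a configuration by a positive function $\mathsf F$ of this kind. It is a constant times a factor $1+f_i(aj)$ for each event on the bond $j$ during the $i$th time interval. The function for $V^*$ is its time reflection. Put $v=\phi[\mathsf F]$ and expand the square of the Hilbert--Schmidt norm. By \eqref{eq:ratio} each of the four terms has modulus $(1+o(1))v^2\Tr e^{-(4+2s)\sH}$, and their signs cancel. Lemma~\ref{lem:compact} bounds the trace.
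\end{proof}

\part{The scaling limit}
\label{part:limit}

\section{The Virasoro relations}
\label{sec:vir}

Fix a sequence of even integers $N\to\infty$ and a free ultrafilter. In this section and the next, limits are taken along that ultrafilter.

Let $\V$ be the space of bounded sequences $\psi_N\in\ran\Pi_K$, for some $K$ independent of $N$, modulo null sequences. List joint eigenvectors of $H_0^N$ and $P$ by increasing energy. By Lemma~\ref{lem:compact}, the limits of those with bounded energy form an orthonormal basis of $\V$. The operators $H_0$, $P$ and $Q_\pm$ act diagonally on it, $P$ has integer spectrum, and $\Tr e^{-\beta H_0}<\infty$ for every $\beta>0$. By Proposition~\ref{prop:ground} and Lemma~\ref{lem:compact}, there is a unique ground state $\Omega$, with $Q_\pm\Omega=-\frac{c_k}{24}\Omega$, and a gap of at least $g_0$ above it.

By Proposition~\ref{prop:bounds}(3), the sequence $H_n^N\psi_N$ defines a vector $H_n\psi$ in the completion of $\V$, with no loss of norm. By Proposition~\ref{prop:bounds}(2) the same holds for $H^N(f)\psi_N$ and $H(f)\psi=\sum\hat f_nH_n\psi$.

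The next proposition plays the part of the L\"uscher--Mack theorem \cite{LM}, with \eqref{eq:Q2} in place of scale invariance.

\begin{proposition}
\label{prop:vir}
The space $\V$ carries two commuting unitary representations $L_n,\overline L_n$ of the Virasoro algebra with the same central element $\mathsf C$. There is a symmetric operator $\mathsf B$ commuting with both, such that
\[
 H_n=L_n+\overline L_{-n}\quad(n\ne0),\qquad Q_+=L_0-\frac{\mathsf C}{24}+\mathsf B,\qquad Q_-=\overline L_0-\frac{\mathsf C}{24}+\mathsf B .
\]
\end{proposition}
\begin{proof}
Let $n\ne0$. By \eqref{eq:Q2} and \eqref{eq:diag}, a matrix element of $[[H_n,Q_+],Q_-]$ between basis vectors is at most $C_nK^2e^{-K}$ for every large $K$. So it vanishes. By \eqref{eq:momentum}, $H_n$ changes $Q_+-Q_-$ by $-n$. Hence it changes $(Q_+,Q_-)$ either by $(-n,0)$ or by $(0,n)$. Call these two parts $L_n$ and $\overline L_{-n}$. They preserve $\V$, and $L_n^*=L_{-n}$ and $\overline L_n^*=\overline L_{-n}$ on $\V$.

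On the lattice only adjacent $h_j$ fail to commute, so
\begin{equation}
 [H_n^N,H_m^N]=\frac ia(e^{ima}-e^{ina})P^N_{n+m}.
 \label{eq:latticecomm}
\end{equation}
Matrix elements of the left side converge, since each factor converges strongly. Taking one index equal to zero shows that the matrix elements of $P^N_n$ converge to those of $P_n=L_n-\overline L_{-n}$ for $n\ne0$. By \eqref{eq:Fasym}, those of $P_0^N$ converge to those of $P_0=Q_+-Q_-$. Thus $[H_n,H_m]=(n-m)P_{n+m}$.

Separate the terms of this identity by the change they make in $(Q_+,Q_-)$. For nonzero $n\ne\pm m$ we get
\[
 [L_n,L_m]=(n-m)L_{n+m},\qquad[\overline L_n,\overline L_m]=(n-m)\overline L_{n+m},\qquad[L_n,\overline L_m]=0 .
\]
The last relation extends to $m=\pm n$, because $5nL_n=[L_{3n},L_{-2n}]$. The identity for $m=-n$ gives
\[
 Z_n:=[L_n,L_{-n}]-2nQ_+=[\overline L_n,\overline L_{-n}]-2nQ_- .
\]
The two expressions show that $Z_n$ commutes with all $L_m$, $\overline L_m$ and $Q_\pm$. The Jacobi identity for $L_n,L_1,L_{-n-1}$ gives $(n-1)Z_{n+1}=(n+2)Z_n-(2n+1)Z_1$. Hence $Z_n=\frac{\mathsf C}{12}n^3-2n\mathsf B$ with central symmetric $\mathsf C$ and $\mathsf B$. Define $L_0$ and $\overline L_0$ by the formulae of the statement.
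\end{proof}

\paragraph{The idea of Proposition~\ref{prop:scalar}.} The central charge measures the fluctuations of the energy in a very small interval. By Lemma~\ref{lem:local} these fluctuations are the same in every state of low energy.

\begin{proposition}
\label{prop:scalar}
The operator $\mathsf C$ is a scalar.
\end{proposition}
\begin{proof}
Take a real nonzero $f\in C_c^\infty(-1,1)$, and put $f_\eps=f(\cdot/\eps)$ and $V(x)=e^{-\eps(\sH+xH^N(f_\eps))}$. By Proposition~\ref{prop:bounds}(1) there is $x_0>0$ such that $\|V(x)\|$ is bounded for complex $|x|\le x_0$, uniformly in $N$ and $\eps$. Let $\psi\in\V$ be a unit eigenvector of $Q_\pm$, $\mathsf B$ and $\mathsf C$, with energy $\En$ and central charge $c_\psi$. The functions
\[
 g_{\psi,\eps}(x)=\lim_N\langle\psi_N,V(x)\psi_N\rangle
\]
are analytic and uniformly bounded. Apply Lemma~\ref{lem:local} for small real $x$. The ground state matrix element shows that $v$ is bounded, and then $g_{\psi,\eps}(x)-g_{\Omega,\eps}(x)\to0$ as $\eps\to0$. By Vitali's theorem the same holds for the second derivatives at zero.

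The Fourier coefficients of $f_\eps$ are $\eps\hat f(\eps n)$, where $\hat f(p)=\frac1{2\pi}\int f(x)e^{-ipx}dx$. Duhamel's formula and conservation of momentum give
\[
 g''_{\psi,\eps}(0)=2\eps^4e^{-\eps(\En+c_k/12)}\int_0^1(1-s)\sum_n|\hat f(\eps n)|^2\langle H_n\psi,e^{-s\eps(H_0-\En)}H_n\psi\rangle\,ds .
\]
For large $|n|$ the vector $H_n\psi$ has energy $\En+|n|$ and squared norm $c_\psi|n|^3/12+O(|n|)$. So the limit as $\eps\to0$ is
\[
 \frac{c_\psi}6\int_0^1(1-s)\int_\R|p|^3|\hat f(p)|^2e^{-s|p|}\,dp\,ds ,
\]
and $c_\psi=c_\Omega$.
\end{proof}

\section{Modular invariance}
\label{sec:modular}

It remains to find the central charge, to show that $\mathsf B=0$, and to determine the multiplicities. Following Cardy \cite{Car}, we compute the torus partition function in both directions. The two directions involve different lengths, and we do not yet know that they have the same limit. For $\lambda>0$ we therefore let $\V^\lambda$ be the limit along the lengths $2\lfloor\lambda N/2\rfloor$, with the same ultrafilter, and put
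\[
 Z^\lambda(x,y)=\Tr_{\V^\lambda}e^{-2\pi(xQ_++yQ_-)},\qquad x,y>0 .
\]

A quarter turn exchanges the two diagrams of a face and preserves the weights of loops on the torus. Hence, for even $M$ and $N$,
\[
 \Tr_{\HH_N}\st(ir)^M=\Tr_{\HH_M}\st(i/r)^N .
\]
By \eqref{eq:Fasym} the individual terms converge when $M/N$ does. By \eqref{eq:domination} and Lemma~\ref{lem:compact} the tails are uniformly small. Thus
\begin{equation}
 Z^\lambda(x,y)=Z^\mu(1/x,1/y)\qquad\text{whenever }xy=(\mu/\lambda)^2 .
 \label{eq:modular}
\end{equation}

We use standard facts on the characters $\chi_\Delta(x)=\Tr_{L(c,\Delta)}e^{-2\pi x(L_0-c/24)}$ of unitary modules \cite{DMS}. For $c\ge1$, $\log\chi_\Delta(x)\sim\pi/(12x)$ as $x\to0$. For $c<1$ there are finitely many unitary weights, and $c$ and the weights are rational \cite{FQS}. The column vector $\chi$ of their characters then satisfies $\chi(1/x)=\sS\chi(x)$, where $\sS$ is real and symmetric, $\sS^2=1$ and $\sS_{0\Delta}>0$. In particular $\chi_\Delta(x)$ is comparable to $e^{\pi c/(12x)}$ for $0<x\le1$.

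\begin{theorem}[The limit representation]
\label{thm:identify}
On $\V$ we have $\mathsf C=c_k$ and $\mathsf B=0$, and $\V\cong\V_k$.
\end{theorem}
\begin{proof}
\emph{Step 1, the central charge.} Fix $\lambda$. By Propositions~\ref{prop:vir} and~\ref{prop:scalar}, $\V^\lambda$ is an orthogonal sum of modules $L(c,\Delta_i)\otimes L(c,\overline\Delta_i)$, on each of which $\mathsf B$ is a scalar $b_i$. So
\[
 Z^\lambda(x,y)=\sum_ie^{-2\pi b_i(x+y)}\chi_{\Delta_i}(x)\chi_{\overline\Delta_i}(y).
\]
For $x\le1$, \eqref{eq:modular}, Lemma~\ref{lem:compact} and the ground state term give
\[
 Z^\lambda(x,x)\le Ce^{\pi c_k/(6x)},\qquad Z^\lambda(x,1)\ge e^{\pi c_k/(12x)} .
\]
The first bound excludes $c\ge1$. It then gives
\begin{equation}
 \sum_ie^{-4\pi xb_i}\le C_\lambda e^{\pi(c_k-c)/(6x)}\qquad(x\le1),
 \label{eq:count}
\end{equation}
so $c\le c_k$. By \eqref{eq:count} the sum $\sum_ie^{-2\pi b_i(x+1)}$ stays bounded as $x\to0$. Hence $Z^\lambda(x,1)\le C_\lambda e^{\pi c/(12x)}$, and the second bound gives $c=c_k$. Letting $x\to0$ in \eqref{eq:count} shows that there are finitely many summands.

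\emph{Step 2, the shift.} Let $M^{\lambda,b}$ be the matrix of multiplicities of the pairs $(\Delta,\overline\Delta)$ among the summands with $b_i=b$. Suppose that $r=(\mu/\lambda)^2$ is irrational. With $y=r/x$, \eqref{eq:modular} becomes the finite sum
\[
 \sum_be^{-2\pi b(x+r/x)}\,\chi(x)^{\mathsf T}D^b\chi(x/r)=0,\qquad D^b=M^{\lambda,b}\sS-\sS M^{\mu,rb}.
\]
Expand it as $\sum_\nu e^{-2\pi\nu x}\sum_bd_{\nu,b}e^{-2\pi br/x}$, where $\nu$ runs through a discrete set bounded below. Suppose that some $d_{\nu,b}$ is nonzero, and take the least such $\nu$. Its inner sum is a nonzero entire function of $1/x$, so it decays at most polynomially as $x\to\infty$. It cannot be cancelled by the later terms, which are exponentially smaller. Hence $\chi(x)^{\mathsf T}D^b\chi(x/r)=0$ for every $b$. The characters are linearly independent and have rational exponents, while $r$ is irrational. So $D^b=0$, that is
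\begin{equation}
 M^{\mu,rb}=\sS M^{\lambda,b}\sS .
 \label{eq:SMS}
\end{equation}
If $M^{\lambda,b}\ne0$, the vacuum entry of the right side is positive. Then $\V^\mu$ contains a state of energy $2rb-c_k/12$. For small $r$ this contradicts the lower bound or the gap unless $b=0$. Thus $\mathsf B=0$.

\emph{Step 3, the multiplicities.} Write $M^\lambda=M^{\lambda,0}$. Apply \eqref{eq:SMS} around three scales $1,\mu,\mu'$ whose squared ratios are irrational. This gives $M^1=\sS M^1\sS$. Also $\Delta-\overline\Delta$ is an integer whenever $M^1_{\Delta\overline\Delta}\ne0$, and $M^1_{00}=1$ because the ground state is unique. So $M^1$ is a physical modular invariant at $c_k$.

By the classification of Cappelli, Itzykson and Zuber \cite{CIZ}, such invariants correspond to pairs of $ADE$ graphs with Coxeter numbers $k+1$ and $k+2$. The pair $(\Delta_{r,s},\Delta_{r,s})$ occurs only if $r$ and $s$ are exponents of the two graphs. For $k\le3$ the only pair is $(A_k,A_{k+1})$, whose matrix is the identity. For $k\ge4$, Lemma~\ref{lem:light} and the gap give a state with $0<L_0=\overline L_0<\Delta_{3,3}$. The only weight in this range is $\Delta_{2,2}$. Since $2$ is not an exponent of $D_n$, $n\ge4$, or of $E_6,E_7,E_8$, the matrix $M^1$ is again the identity.
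\end{proof}

\section{Convergence on the circle and on the line}
\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $K$ outside the spectrum of $H_0$ on $\V_k$. Along the ultrafilter, Theorem~\ref{thm:identify} provides unitaries $U_N$ from $\{H_0\le K\}$ onto $\ran\Pi_K$ with two properties. They carry each eigenspace of $H_0$ onto the span of the eigenvectors whose energies approach that eigenvalue, and $\|H_n^NU_N\psi-U_NH_n\psi\|\to0$ for $\psi$ of energy at most $K-|n|$. The sequence of lengths was arbitrary. So such unitaries exist for all large even $N$, with errors tending to zero. Let $K$ increase sufficiently slowly with $N$, and extend $U_N$ by zero to obtain $J_N$.

This gives (1), and (2) for trigonometric polynomials. Proposition~\ref{prop:bounds}(2) extends (2) to smooth $f$. By \eqref{eq:latticecomm}, each $P_n^N$ is a convergent scalar multiple of a commutator of two modes, so (3) follows from (2).

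For (4), let $f$ be real. By (2),
\[
 \|\varphi(H^N(f))J_N\psi-J_N\varphi(H(f))\psi\|\to0
\]
for $\varphi(x)=(x\pm i)^{-1}$ and $\psi$ in the dense space $(H(f)\pm i)\V_k$, hence for all $\psi$. The Stone--Weierstrass theorem extends this to all $\varphi\in C_0(\R)$. Applied to $e^{ix}\varphi(x)$, it gives the assertion for one exponential on a dense set of vectors. Since all the operators are contractions, (4) follows by induction on $r$.
\end{proof}

\begin{remark}[The conformal net]
\label{rem:net}
The unitary $e^{iH(f)}$ represents the pair of flows $(\exp f,\exp(-f))$ in the projective representation of two copies of the diffeomorphism group \cite{GW}. For an open arc $I$ that is not dense, these pairs, with $f$ supported in $I$, generate $\mathrm{Diff}_c(I)\times\mathrm{Diff}_c(I)$. Indeed $\mathrm{Diff}_c(I)$ is simple \cite{Thu}, so the subgroup they generate projects onto both factors. It is then either the whole product or the graph of an automorphism inverting every flow. Such an automorphism $\rho$ would make $g^{-1}\rho(g)$ commute with all flows, so it would be the identity, a contradiction. Hence the limits in Theorem~\ref{thm:main}(4) of Temperley--Lieb unitaries localized in $I$ generate the algebra of the two-dimensional Virasoro net for the double cone over $I$.
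\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:line}]
We may take the $f_i$ real. Write $\mathcal S_\ell(s)$ for the Schwinger function in the statement. Let $\mathcal S_{N,\ell}(s)$ be its analogue in the ground state $\Omega_N$ of the ring. With $\eps=a\ell$ small and $f_{i,\eps}=f_i(\cdot/\eps)$,
\[
 \mathcal S_{N,\ell}(s)=\eps^r\langle\Omega_N,H^N(f_{1,\eps})e^{-s_1\eps\sH}\cdots e^{-s_{r-1}\eps\sH}H^N(f_{r,\eps})\Omega_N\rangle .
\]

\emph{Step 1, infinite volume.} Insert a word in the $e_j$ into a configuration on the torus. This changes the weight by a bounded factor. If a loop surrounds the word inside a large box, the factor is determined in that box, and it is the function whose expectation defines $\omega_k$ in \cite[Proposition~8.5]{Ev}. Such a loop exists with probability close to one. By \eqref{eq:ratio}, with the length of the torus tending to infinity, the vector states of $\Omega_N$ therefore converge locally to $\omega_k$. The dynamics converge in norm on local elements, so real time correlations converge. They are the boundary values of the Schwinger functions, which for fixed $\ell$ are uniformly bounded and analytic in $\Re s_i>0$. Hence $\mathcal S_{N,\ell}\to\mathcal S_\ell$ as $N\to\infty$.

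\emph{Step 2, uniformity in $\ell$.} By Proposition~\ref{prop:bounds}(1), the operators
\[
 (\eps\sH+1)^{-1/2}\,\eps H^N(f_{i,\eps})\,(\eps\sH+1)^{-1/2}
\]
are uniformly bounded. So the functions $\mathcal S_{N,\ell}$ and $\mathcal S_\ell$ form a normal family in $\Re s_i>0$.

Choose disjoint ordered time intervals $I_1,\dots,I_r$. Let $V(x)$ be the imaginary time evolution in which $x_iH^N(f_{i,\eps})$ is added to $\sH$ during $\eps I_i$. The function $\langle\Omega_N,V(x)\Omega_N\rangle$ is analytic and uniformly bounded in a fixed polydisc. Up to sign, its derivative $\partial_1\cdots\partial_r$ at zero is the integral of $\mathcal S_{N,\ell}$ over insertion times in $I_1\times\dots\times I_r$. For small real $x$, Lemma~\ref{lem:local} shows that the function is $(1+O(\theta(C\eps)))v(x)$, where $C$ depends on the $f_i$ and $I_i$, and $v(x)$ is independent of $N$ at fixed $\ell$. So it changes by $o(1)$ when $N$ is replaced by any larger length, uniformly in $\ell\ge1$ as $\eps\to0$. Vitali's theorem transfers this to the derivative, and normality removes the integration over times. With Step~1,
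\[
 \mathcal S_{N,\ell}(s)-\mathcal S_\ell(s)\to0\qquad\text{as }\eps=2\pi\ell/N\to0,\text{ uniformly in }\ell\ge1 .
\]

\emph{Step 3, the scaling limit.} Let $\ell$ and $N$ tend to infinity with $2\pi\ell/N\to\eps>0$. By Proposition~\ref{prop:bounds}(2), the operators $H^N(f)e^{-s\sH}$ are bounded uniformly in $N$ by a smooth seminorm of $f$. By Theorem~\ref{thm:main} they converge strongly. So $\mathcal S_{N,\ell}$ converges to the vacuum Schwinger function of $T_{00}$ on a circle of length $2\pi/\eps$. The Ward identities express that function through rational functions of exponentials, and as $\eps\to0$ it tends to the vacuum Schwinger function on the line \cite{DMS}. With Step~2 this proves the convergence. For $r=2$ the limiting kernel is
\[
 \frac1{4\pi^2}\int_\R\frac{c_k}{12}|p|^3e^{-s_1|p|+ip(x-y)}\,dp=\frac{c_k}{4\pi^2}\Re\frac1{(s_1+i(x-y))^4}.\qedhere
\]
\end{proof}

\section{Overview}
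\label{sec:scope}

Theorems~\ref{thm:main} and~\ref{thm:line} establish the conformal description which is taken as background in \cite[Section~12]{Ev}, for the stress tensor and the net it generates. In particular the central charge $c_k$ can be read from the two-point function of the Temperley--Lieb generators in the state $\omega_k$.

We have treated the periodic chain of even length and the infinite chain. The conjectures of Zini and Wang \cite{ZW} concern chiral limits, which arise from open chains, and they are not proved here. The compactness argument gives no rate of convergence in Theorem~\ref{thm:main}. We have also not constructed lattice approximations to the primary fields, or matched the objects of the Drinfeld centre in \cite{Ev} with the sectors of the limiting net.

Unitarity is essential to the method. Lemma~\ref{lem:norm} and Proposition~\ref{prop:comm} hold in every Hilbert affine Temperley--Lieb module at these values of $\delta$. Koo and Saleur also formulated their conjecture for representations in which the $E_j$ are not self-adjoint, where the expected Virasoro modules are not completely reducible \cite{GJS}. There the faces are not unitary on the boundary of the strip, and our argument does not apply.

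\end{document}
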